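\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{corol}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}\newtheorem{rem}[prop]{Remark}

\newcommand{\Xb}{\overline{X}}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ph}{\widehat P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The exceptional locus of a compactified ball quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Xb$ be the toroidal compactification of a ball quotient by a torsion free lattice whose parabolic elements are unipotent. We prove that all entire curves of $\Xb$, and all subvarieties which are not of general type, lie in the boundary or in an algebraic subset of dimension at most $124$. The lattice need not be arithmetic, its dimension is arbitrary, and we do not pass to a cover. This proves a conjecture of Cadorel up to the value of the constant, and gives the Green--Griffiths--Lang conjecture for every subvariety of dimension at least $125$ which is not contained in the boundary.

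We also obtain the conjectured constant $5$ for all Picard modular varieties, except those attached to finitely many imaginary quadratic fields.
\end{abstract}

\section{Introduction}

An \emph{entire curve} in a complex variety is a non-constant holomorphic map from $\C$ to this variety. Positivity of the canonical bundle is expected to confine all such curves to a proper algebraic subset.

\begin{conj}[Green--Griffiths \cite{GG80}, Lang \cite{Lan86}]\label{ggl}
Let $V$ be a complex projective variety of general type. There is a proper algebraic subset of $V$ which contains all entire curves, and all positive dimensional subvarieties which are not of general type.
\end{conj}

The case of surfaces has just been settled by Guo, Hou and Xie \cite{GHX26}. In higher dimension the conjecture is open, and compactified locally symmetric varieties are among its classical test cases. We will be concerned with quotients of the ball.
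\medskip

Throughout the paper, $n\geq2$, and $\Gamma\subset\operatorname{Aut}(\B^n)$ is a non-uniform torsion free lattice whose parabolic elements are unipotent. By \cite{AMRT,Mok12}, the quotient $X=\Gamma\backslash\B^n$ has a smooth projective compactification $\Xb=X\sqcup D$, where $D$ is a disjoint union of abelian varieties with negative normal bundle. Although $X$ is hyperbolic, $\Xb$ need not be hyperbolic modulo $D$. Hirzebruch \cite{Hir84} found an example birational to an abelian surface, and Memariansorkhabi and Yeung \cite{MY26} have constructed examples in every dimension which carry rational curves not contained in $D$.

These phenomena disappear in covers which ramify enough along the boundary. For arithmetic quotients of bounded symmetric domains, this is the content of the theorems of Nadel \cite{Nad89}, Rousseau \cite{Rou16} and Brunebarbe \cite{Bru20}. For the ball, the positivity of the cotangent bundle of such covers, or of quotients with deep cusps, was studied by Cadorel \cite{Cad21} and Memariansorkhabi \cite{Mem}.

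Concerning $\Xb$ itself, Bakker and Tsimerman \cite{BT18} proved that $K_{\Xb}+(1-\lambda)D$ is ample for $0<\lambda<\frac{n+1}{2\pi}$. Cadorel \cite{Cad18} deduced that the subvarieties of dimension at least $6$ which meet $X$ are of general type. His criterion, like Nadel's, constrains entire curves only when $\lambda>\frac{n+1}{2}$, so a factor $\pi$ is missing in every dimension. He was led to the following prediction, stated for arithmetic lattices.

\begin{conj}[{\cite[Conjecture 1.3]{Cad18}}]\label{cad}
If $n\geq6$, there is an algebraic subset $\Sigma\subset\Xb$ of dimension at most $5$ such that $D\cup\Sigma$ contains all entire curves and all subvarieties which are not of general type.
\end{conj}

This asks for much more than Conjecture \ref{ggl} for $\Xb$. By Noetherian induction, it amounts to Conjecture \ref{ggl} for \emph{all} subvarieties of dimension at least $6$ which meet $X$. Our main result proves it, for all lattices, with $5$ replaced by another absolute constant.

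\begin{thm}\label{main}
There is an algebraic subset $\Sigma\subset\Xb$, with $\dim\Sigma\leq124$, such that the following holds.
\begin{enumerate}\itemsep0em
\item Every entire curve of $\Xb$ lies in $D\cup\Sigma$.
\item If $V\not\subset D\cup\Sigma$ is a positive dimensional subvariety, the desingularizations of $V$ have big cotangent bundle, and $V$ is of general type.
\item Given a polarization of $\Xb$, there is $c>0$ such that $2g(C)-2\geq c\deg C$ for every irreducible curve $C\not\subset D\cup\Sigma$, where $g(C)$ is the geometric genus.
\end{enumerate}
\end{thm}

\begin{corol}
Conjecture \ref{ggl} holds for every subvariety $V\subset\Xb$ with $V\not\subset D$ and $\dim V\geq125$. In particular, it holds for $\Xb$ if $n\geq125$.
\end{corol}

We do not reach the constant $5$ in this generality (see Remark \ref{limit}).
\medskip

Theorem \ref{main} follows from a positivity property of the cotangent bundle. Let $Q=P(T_{\Xb})$ be the bundle of tangent lines. Over $X$, the Bergman metric induces a metric on $\cO_Q(1)$, whose Chern form $\omega$ is positive.

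\begin{thm}\label{volume}
Let $Y\subset Q$ be a subvariety of dimension $d\geq125$ which does not lie over $D$. Then $\cO_Q(1)|_Y$ is big. More precisely,
$$
\vol\big(\cO_Q(1)|_Y\big)\ \geq\ (1-\lambda_d)\int_{Y\cap Q|_X}\omega^d,
\qquad\text{where}\quad
\lambda_d=\frac{10}{d}+\frac{125\,000}{1.1^{\,d}-d^2/10}<0.93 .
$$
\end{thm}

Since $Y$ is arbitrary, this theorem can be applied again to the zero locus of any symmetric differential that it produces. This is why we never have to study curves tangent to a foliation.

Let us describe the method. Logarithmic symmetric differentials are abundant on $Y$, and we have to bound the cost of removing their poles. In the tradition of Hwang--To \cite{HT02} and Bakker--Tsimerman, we compare this cost with the volume of $Y$ in neighborhoods of the cusps. Those authors use embedded neighborhoods, such as disjoint horoballs, which are too small for our purpose. We use instead regions of $Q$, which extend far from a cusp in the directions pointing towards it, and we allow them to overlap. Enlarging these regions by a factor $1.1$ gains a factor comparable to $1.1^d$ in the volume estimate. The main point is that the number of enlarged regions through a given point is bounded \emph{independently of $n$}. The room needed for this comes from the inequality $\pi<4$.

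\subsection{Application to Picard modular varieties}

If $\Gamma$ is arithmetic, it is commensurable with the projective unitary group of a hermitian lattice over an imaginary quadratic field $K$. Integrality then restricts the way in which horoballs can overlap, and the same volume estimate gives the conjectured constant.

\begin{thm}\label{picard}
Assume that $\Gamma$ is arithmetic, attached to the field $K$. If $|\disc K|>10^6$, then Conjecture \ref{cad} holds for $\Xb$. If $|\disc K|>2^{36}$, its conclusion holds for every $n\geq2$, with $\dim\Sigma\leq1$.
\end{thm}

The excluded fields do not depend on $n$, and $\Gamma$ need not be a congruence subgroup.

\subsection{Organization of the paper}

Section \ref{local} takes place on the ball. We define the regions mentioned above, bound their overlaps, and construct Finsler metrics adapted to them. In Section \ref{global}, we turn these facts into inequalities between intersection numbers, and we prove Theorems \ref{volume} and \ref{main}. Section \ref{arith} contains the proof of Theorem \ref{picard}.

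Subvarieties are irreducible, $P(\cdot)$ denotes the bundle of lines, and $dd^c=\frac{i}{2\pi}\partial\overline\partial$.

\section{Cusps and tangent directions}\label{local}

\subsection{Horoballs and the toroidal compactification}

Endow $\C^{n+1}$ with a hermitian form $\ip{\cdot}{\cdot}$ of signature $(1,n)$, linear in the first variable, and view $\B^n$ as the set of positive lines. The stabilizer in $\Gamma$ of a parabolic fixed point is a lattice in a Heisenberg group. Its center is generated by a transformation
$$
T_v(x)=x+i\ip{x}{v}\,v,
$$
where $v$ is a null vector, determined up to a scalar of modulus one. We choose one such $v$ for each parabolic fixed point, and call these the \emph{cusp vectors}. The following form of Shimizu's lemma is well known (compare \cite{Par98}).

\begin{lem}\label{shimizu}
Distinct cusp vectors $v,v'$ satisfy $|\ip{v}{v'}|\geq2$.
\end{lem}
\begin{proof}
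The plane spanned by $v,v'$ has signature $(1,1)$, so $\ip{v}{v'}\neq0$. The product $T_vT_{v'}$ is the identity on the orthogonal of this plane. On the plane, it has determinant $1$ and trace $2-|\ip{v}{v'}|^2$. If $|\ip{v}{v'}|<2$, it is therefore a non-trivial element of a compact subgroup of $\operatorname{Aut}(\B^n)$. This is impossible, since $\Gamma$ is discrete and torsion free.
\end{proof}

Let $\xi$ be a non-zero tangent vector at a point $[x]\in\B^n$, with $\ip{x}{x}=1$. The line $\C\xi$ corresponds to a vector $e\in x^\perp$ with $\ip{e}{e}=-1$. Up to a scalar of modulus one, a cusp vector can be written
\begin{equation}\label{decomp}
v=\sqrt{\rho}\,(x+\zeta e+p),\qquad p\perp x,e,\qquad |\zeta|^2+(p,p)=1,
\end{equation}
where $\rho=\rho_v=|\ip{x}{v}|^2$, and $(\cdot,\cdot)=-\ip{\cdot}{\cdot}$ is positive definite on $x^\perp$. For two distinct cusp vectors, Lemma \ref{shimizu} reads
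\begin{equation}\label{sep}
\rho\rho'\,\big|1-\zeta\overline{\zeta'}-(p,p')\big|^2\geq4.\qquad\text{In particular,}\quad \rho\rho'\geq1 .
\end{equation}
Thus the horoballs $\{\rho_v<1\}$ are disjoint.

\begin{defi}
With these notations, we attach to $v$ and to the direction $[\xi]$ the numbers
$$
\theta=|\zeta|^2,\qquad a=\frac{\rho\,(1+\theta)}{2\pi},\qquad b=\frac{1-\theta}{1+\theta}.
$$
\end{defi}
We have $a>0$, $0\leq b\leq1$, and
\begin{equation}\label{ab}
\rho=\pi a(1+b),\qquad \rho(1-\theta)=2\pi ab .
\end{equation}
The meaning of $a$ and $b$ will appear in Lemma \ref{monomial}.
\medskip

We will also use Siegel coordinates. Fix a cusp vector $v$, a null vector $v^*$ with $\ip{v^*}{v}=1$, and a basis $(f_j)$ of $\{v,v^*\}^\perp$, orthonormal for $(\cdot,\cdot)$. Writing $x=v^*-izv+\sqrt2\sum w_jf_j$ identifies $\B^n$ with
$$
\{(z,w)\in\C\times\C^{n-1}\ ;\ y:=\im z-|w|^2>0\}.
$$
Then $T_v$ is the translation $z\mapsto z-1$, and $\rho=\frac1{2y}$. We normalize the Bergman metric to be the Levi form of $-\log y$. For $\xi=(\xi_z,\xi_w)$, we have $\partial y(\xi)=\frac{\xi_z}{2i}-\overline w\cdot\xi_w$, and
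\begin{equation}\label{metric}
\|\xi\|^2=\frac{|\partial y(\xi)|^2}{y^2}+\frac{|\xi_w|^2}{y},\qquad 1-\theta=\frac{|\xi_w|^2}{y\,\|\xi\|^2}.
\end{equation}
The second formula holds because $|\partial\log\rho\,(\xi)|=|\zeta|\,\|\xi\|$, as one sees by differentiating $\rho$ along $t\mapsto[x+te]$.

Let $\kappa$ be the cusp of $X$ defined by $v$, and $\Gamma_\kappa$ the stabilizer of $[v]$. We recall the following facts from \cite{AMRT,Mok12}. The functions $q=e^{2\pi iz}$ and $w_j$ give local coordinates along the component $D_\kappa=\{q=0\}$ of $D$. The manifold $U_\kappa=(\Gamma_\kappa\backslash\B^n)\sqcup D_\kappa$ is a disk bundle over $D_\kappa$, in which the sets $\{\rho\leq\mathrm{const}\}\cup D_\kappa$ are compact. The natural map $U_\kappa\to\Xb$ is a local biholomorphism, and by \eqref{sep} it is injective on $\{\rho<1\}\cup D_\kappa$. Finally, there is a morphism $\Xb\to X^*$ to a projective variety, which is an isomorphism on $X$ and contracts each $D_\kappa$ to a point.

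\subsection{An upper bound on the number of nearby cusps}

The number of horoballs $\{\rho_v\leq\pi\}$ through a point cannot be bounded independently of $n$ by means of \eqref{sep}. This changes when we take a tangent direction into account. The proof uses positive definite kernels, as in the classical bounds for spherical codes \cite{Ran55,DGS77}.

\begin{prop}\label{packing}
For any tangent direction, at most $M:=125\,000$ cusp vectors satisfy $a+b\leq1.1$.
\end{prop}
\begin{proof}
By \eqref{ab}, such a cusp vector satisfies
\begin{equation}\label{bounds}
\rho\leq\pi(1.1-b)(1+b)\leq\pi(1.05)^2<\sqrt{12},\qquad \rho(1-\theta)\leq2\pi(0.55)^2<1.901 .
\end{equation}
Cover the closed unit disk by $625$ squares of side $0.08$. Let $v_1,\dots,v_k$ be cusp vectors as in the statement, whose coordinates $\zeta_j$ lie in the same square. It suffices to show that $k\leq200$, and we may assume that $k\geq2$.

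Since $|1-\zeta_j\overline{\zeta_l}|^2=(1-\theta_j)(1-\theta_l)+|\zeta_j-\zeta_l|^2$, we have
\begin{equation}\label{tangential}
\rho_j\rho_l\,|1-\zeta_j\overline{\zeta_l}|^2\leq1.901^2+12\cdot0.0128<3.77 .
\end{equation}
Comparing with \eqref{sep}, we see that no $p_j$ vanishes, so $|\zeta_j|<1$. The hermitian matrix
$$
z_{jl}=\frac{(p_j,p_l)}{1-\zeta_j\overline{\zeta_l}}=\sum_{m\geq0}(\zeta_j^mp_j,\zeta_l^mp_l)
$$
is positive semi-definite, with diagonal entries equal to $1$. In particular $|z_{jl}|\leq1$. By \eqref{sep} and \eqref{tangential}, we have $|1-z_{jl}|^2\geq4/3.77$ for $j\neq l$.

Let $r=0.99$. The identity $|1-rz|^2=r|1-z|^2+(1-r)(1-r|z|^2)$ gives $|1-rz_{jl}|^2\geq1.05$ for $j\neq l$. By Schur's product theorem, the matrix with entries $-\log(1-rz_{jl})=\sum_{m\geq1}r^mz_{jl}^m/m$ is positive semi-definite. The sum of its entries is non-negative, so
$$
0\leq k\log100-\frac{k(k-1)}{2}\log1.05 .
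$$
Hence $k\leq1+2\log100/\log1.05<200$.
\end{proof}

\subsection{Finsler metrics with prescribed singularities at a cusp}

Fix a cusp vector and the corresponding Siegel coordinates. A \emph{weight} will be a function $u$ of a non-zero tangent vector such that $u(t\xi)=u(\xi)+\log|t|^2$. Weights are the same as metrics on $\cO(1)$, and such a metric is semipositive when its weight is plurisubharmonic (psh). The Bergman weight is $u_0=\log\|\xi\|^2$.

For $\alpha>0$ and $0\leq\beta\leq1$, consider the psh weight
$$
\psi_{\alpha,\beta}=-4\pi\alpha\im z+(1-\beta)\log|\xi_z/2|^2+\beta\log|\xi_{w_1}|^2 .
$$
Up to a constant, it is the weight of the monomial $q^\alpha\,dz^{1-\beta}\,dw_1^\beta$. The next lemma says that the norm of this monomial is largest in a direction where $(a,b)=(\alpha,\beta)$. We use the convention $0^0=1$.

\begin{lem}\label{monomial}
The function $\psi_{\alpha,\beta}-u_0$ attains its maximum $\mu_{\alpha,\beta}$ in a direction where $(a,b)=(\alpha,\beta)$. Moreover, for $0<\delta<1$ there is a constant $C_\delta$, independent of $\alpha$ and $\beta$, such that
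\begin{equation}\label{decay}
\exp(\psi_{\alpha,\beta}-\mu_{\alpha,\beta}-u_0)\leq C_\delta\,e^{-4\pi(1-\delta)\alpha y}\,(1-\theta)^\beta .
\end{equation}
\end{lem}
\begin{proof}
Assume that $\|\xi\|=1$. Write $h=\im z$, $\theta=\cos^2\varphi$ and $y=h\cos^2\chi$, with $\varphi\in[0,\frac\pi2]$ and $\chi\in[0,\frac\pi2[$. By \eqref{metric},
$$
|w|=\sqrt y\tan\chi,\qquad|\xi_w|=\sqrt y\sin\varphi,\qquad
|\xi_z/2|\leq y\cos\varphi+|w||\xi_w|=y\,\frac{\cos(\varphi-\chi)}{\cos\chi}.
$$
Consequently,
\begin{equation}\label{majorant}
e^{\psi_{\alpha,\beta}-u_0}\leq h^{2-\beta}e^{-4\pi\alpha h}\,g(\varphi,\chi),\qquad
g=\cos^2\chi\,\cos^{2-2\beta}(\varphi-\chi)\,\sin^{2\beta}\varphi .
\end{equation}
For each $(h,\varphi,\chi)$, equality is achieved by taking $w$ and $\xi_w$ to be non-negative multiples of the first basis vector, and $\xi_z=2i(y\cos\varphi+|w||\xi_w|)$. So we only have to maximize the right hand side. The factor depending on $h$ is maximal at $h=\frac{2-\beta}{4\pi\alpha}$.

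Suppose that $0<\beta<1$. The function $\log g$ is concave, and its critical points are given by
$$
\tan\chi=(1-\beta)\tan(\varphi-\chi)=\beta\cot\varphi .
$$
These equations are satisfied for
$$
\cos^2\varphi=\frac{1-\beta}{1+\beta},\qquad\tan^2\chi=\frac{\beta(1-\beta)}2 .
$$
The same formulas give a maximum of $g$ when $\beta=0$ or $1$, since they then give $g=1$. At this point we have $b=\beta$. As $1+\tan^2\chi=\frac12(2-\beta)(1+\beta)$, we also have $y=\frac{1}{2\pi\alpha(1+\beta)}$, so $a=\alpha$ by \eqref{ab}.

Taking $(h,\varphi,\chi)=(\frac1\alpha,\frac\pi4,0)$ shows that $e^{\mu_{\alpha,\beta}}\geq\frac12e^{-4\pi}\alpha^{\beta-2}$. By \eqref{majorant}, the left hand side of \eqref{decay} is then at most
$$
2e^{4\pi}(\alpha h)^{2-\beta}e^{-4\pi\alpha h}(1-\theta)^\beta .
$$
Since $h\geq y$ and $1\leq2-\beta\leq2$, this gives \eqref{decay}.
\end{proof}

\begin{prop}\label{envelope}
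Let $s>0$ and $\epsilon\in\{0,1\}$. There is a locally bounded, $\Gamma_\kappa$-invariant psh weight $u$ over $\B^n$ with the following properties.
\begin{enumerate}\itemsep0em
\item We have $u=u_0$ wherever $a+\epsilon b\geq s+\epsilon$.
\item Let $0<\delta<1$. For $w$ in a bounded set, $y\geq1$ and $|\xi_z|^2+|\xi_w|^2=1$, we have
$$
u\leq(1-\delta)\Big[s\log|q|^2+\epsilon\log\big(|q|^2+|\xi_w|^2\big)\Big]+\log y+O(1).
$$
\end{enumerate}
\end{prop}
\begin{proof}
Let $G$ be the group generated by the Heisenberg group of the cusp and by the rotations $U(n-1)$ in the variable $w$. It contains $\Gamma_\kappa$, and it preserves $u_0$, $y$ and $\theta$. It is transitive on the directions with given $(y,\theta)$: a Heisenberg translation brings the base point to $z=iy$, $w=0$, where the claim follows from \eqref{metric}.

Let $u$ be the upper semicontinuous regularization of
$$
\sup\big\{\psi_{\alpha,\beta}\circ\gamma-\mu_{\alpha,\beta}\ ;\ \gamma\in G,\ \alpha+\epsilon\beta\geq s+\epsilon\big\}.
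$$
All these functions are psh and bounded above by $u_0$, so $u$ is a $G$-invariant psh weight with $u\leq u_0$. Any tangent vector has a $G$-translate with $\xi_z\neq0$, so the terms with $\beta=0$ show that $u$ is locally bounded below. The first property follows from Lemma \ref{monomial} and transitivity.

For the second one, insert $\alpha\geq s+\epsilon(1-\beta)$ in \eqref{decay}. This gives
$$
e^{u-u_0}\leq C_\delta\Big[e^{-4\pi sy}\big(e^{-4\pi y}+1-\theta\big)^\epsilon\Big]^{1-\delta}.
$$
In the range considered, $e^{-4\pi y}$ is comparable to $|q|^2$, and \eqref{metric} gives $C^{-1}y^{-2}\leq\|\xi\|^2\leq C$. Hence $u_0\leq O(1)$ and $1-\theta\leq Cy|\xi_w|^2$, and the result follows.
\end{proof}

\section{Positivity of the cotangent bundle}\label{global}

\subsection{Intersection numbers along the boundary}

We compare $Q$ with $P=P(T_{\Xb}(-\log D))$ by means of a blow-up, as in \cite{Cad21}. Along $D$, we have the exact sequences
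\begin{equation}\label{sequences}
0\to\cO_D\to T_{\Xb}(-\log D)|_D\to T_D\to0,\qquad
0\to T_D\to T_{\Xb}|_D\to\cO_D(D)\to0 .
\end{equation}
The first one defines a section $Z\subset P$ over $D$, with local equations $q=0$, $\xi_w=0$. The birational map $P\dashrightarrow Q$ is given by $[\xi_z:\xi_w]\mapsto[2\pi iq\,\xi_z:\xi_w]$. Its graph $\Ph\subset P\times_{\Xb}Q$ is therefore the blow-up of $P$ along $Z$.

Let $E\subset\Ph$ be the exceptional divisor, and let $\Delta$ and $H$ be the pull-backs of $D$ and $\cO_P(1)$. The divisor $\Delta-E$ is effective, and $H|_E$ is trivial. We put
$$
A=-\Delta,\qquad B=H-E .
$$
Then $B$ is the pull-back of $\cO_Q(1)$. Since $T_D$ is trivial and $\cO_D(-D)$ is ample, the duals of the middle terms in \eqref{sequences} are nef. Thus \emph{$A$, $B$ and $H$ are nef on $\Delta$}.
\medskip

From now on, $Y\subset\Ph$ is a subvariety of dimension $d\geq1$ which is not contained in $\Delta$, and all intersection numbers are computed on $Y$. Consider the non-negative numbers
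$$
m_k=\Delta\cdot A^{k-1}H^{d-k}\quad(1\leq k\leq d),\qquad
e_k=E\cdot A^kB^{d-1-k}\quad(0\leq k<d),\qquad e_d=0 .
$$

\begin{lem}\label{numbers}
We have $e_{k-1}\leq m_k+e_k$ for $1\leq k\leq d$. Moreover, for any $s>0$,
\begin{align}
H^d-(H-s\Delta)^d&=\sum_{k=1}^d\binom dks^km_k,\label{loss0}\\
H^d-(H-s\Delta-E)^d&=e_0+\sum_{k=1}^d\binom dks^k(m_k+e_k).\label{loss1}
\end{align}
\end{lem}
\begin{proof}
Since $H-B=E$ and $H|_E$ is trivial, we have $A^k(H^{d-k}-B^{d-k})=e_k$ for $0\leq k\leq d$. For $k\geq1$ we also have $-A^kH^{d-k}=m_k$, and so $-A^kB^{d-k}=m_k+e_k$. Expanding $(H+sA)^d$ and $(B+sA)^d$ gives the two formulas. Finally,
$$
m_k+e_k-e_{k-1}=(\Delta-E)\cdot A^{k-1}B^{d-k}\geq0.\qedhere
$$
\end{proof}

\subsection{Lower bounds on the volume near a cusp}

Fix $0<\rho_0\leq\frac15$. For each cusp $\kappa$ of $X$, let $S_\kappa\subset\Ph$ be the preimage of the embedded neighborhood $\{\rho\leq\rho_0\}\cup D_\kappa$. Choose a smooth metric on $H$ which is given by $u_0$ outside $\bigcup S_\kappa$, and let $\eta$ be its Chern form. Thus $\eta=\omega>0$ outside $\bigcup S_\kappa$. We do not require $\eta$ to be semipositive inside these sets.

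Let $\Ph_\kappa=\Ph\times_{\Xb}U_\kappa$, and let $Y_\kappa\subset\Ph_\kappa$ be the preimage of $Y$. We regard $S_\kappa$ also as a subset of $\Ph_\kappa$, and we write $\Delta_\kappa$, $E_\kappa$ for the parts of $\Delta$, $E$ over $D_\kappa$. On $\Ph_\kappa$, we endow $H$ with the smooth weight $u_\kappa$ which agrees with the chosen metric on $S_\kappa$, and with $u_0$ elsewhere. Let $\eta_\kappa$ be its Chern form. For $s>0$ and $\epsilon\in\{0,1\}$, define the compact set
$$
R_\kappa(s,\epsilon)=\{a+\epsilon b\leq s+\epsilon\}\cup\Delta_\kappa\ \subset\ \Ph_\kappa .
$$

\begin{lem}\label{mass}
Let $s>0$ be rational, and let $\Omega=R_\kappa(s,\epsilon)\cup S_\kappa$. Then
$$
\int_{Y_\kappa\cap\Omega}\eta_\kappa^d\ \geq\ H^d-(H-s\Delta_\kappa-\epsilon E_\kappa)^d .
$$
\end{lem}
\begin{proof}
Let $0<\delta<\frac12$ be rational, and put $t=1-2\delta$ and $N=t(s\Delta_\kappa+\epsilon E_\kappa)$.

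We first note that $H-N$ has a smooth semipositive metric near $\Delta_\kappa$. If $\epsilon=1$, this class equals $(1-t)H+tB+tsA$ near $\Delta_\kappa$. The class $(1-t)H+tB$ is nef on $\Delta_\kappa$, and it is relatively ample over $D_\kappa$ because $\Ph\subset P\times_{\Xb}Q$. As $A$ comes from an ample class on $D_\kappa$, we see that $H-N$ is ample on $\Delta_\kappa$. Now $\Delta_\kappa$ is a fiber of $\Ph\to X^*$, and ampleness is an open condition in proper families \cite[Theorem 1.2.17]{Laz04}. Hence a multiple of $H-N$ is globally generated in a neighborhood of $\Delta_\kappa$, which gives the metric. If $\epsilon=0$, the same argument applies on $P$.

We view this metric as a psh weight $\psi$ on $H$, defined near $\Delta_\kappa$. In local coordinates, for $|\xi_z|^2+|\xi_w|^2=1$,
$$
\psi=t\Big[s\log|q|^2+\epsilon\log\big(|q|^2+|\xi_w|^2\big)\Big]+O(1).
$$
Let $u$ be the weight given by Proposition \ref{envelope}. Then $u-\psi\leq\delta s\log|q|^2+\log y+O(1)$, which tends to $-\infty$ along $\Delta_\kappa$. Choose a small closed horoball neighborhood of $\Delta_\kappa$, contained in $S_\kappa$ and in the domain of $\psi$. On this neighborhood, replace $u$ by $\max(u,\psi-C)$, where $C$ is so large that the maximum equals $u$ near its boundary. We get a psh weight $u'$ on $\Ph_\kappa$, equal to $\psi-C$ near $\Delta_\kappa$ and to $u_0$ outside $\Omega$.

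Let $\ell$ be a function supported in $S_\kappa$, with logarithmic poles along $N$, such that $dd^c\ell=[N]-\gamma$ for a smooth form $\gamma$. The function $\phi=u'-u_\kappa-\ell$ is bounded, it vanishes outside $\Omega$, and
$$
T=\eta_\kappa-\gamma+dd^c\phi\geq0 .
$$
Pull these objects back to a desingularization of $Y_\kappa$, where $T^d$ is a positive measure by \cite{BT82}. The difference $T^d-(\eta_\kappa-\gamma)^d$ is the $dd^c$ of a current with compact support lying over $\Omega$. So, for any relatively compact open set $\Omega'\supset\Omega$,
$$
\int_{Y_\kappa\cap\Omega'}(\eta_\kappa-\gamma)^d=\int_{Y_\kappa\cap\Omega'}T^d\geq0 .
$$
On the other hand, $\eta_\kappa^d-(\eta_\kappa-\gamma)^d$ is supported in $S_\kappa$, so its integral can be computed on $Y$, and equals $H^d-(H-N)^d$. Therefore $\int_{Y_\kappa\cap\Omega'}\eta_\kappa^d\geq H^d-(H-N)^d$. We conclude by shrinking $\Omega'$ to $\Omega$ and letting $\delta\to0$.
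\end{proof}

We now add up the contributions of the cusps.

\begin{prop}\label{sum}
The line bundle $H$ is nef, and $H^d\geq\int_{Y\setminus\Delta}\omega^d>0$. Moreover, if $c_k=\binom dk10^{-k}$, then
\begin{equation}\label{two}
\sum_{k=1}^dc_km_k\leq H^d,\qquad\sum_{k=0}^dc_ke_k\leq M\,H^d .
\end{equation}
\end{prop}
\begin{proof}
If $s\leq\frac{\rho_0}{2\pi}$, then $R_\kappa(s,0)\subset S_\kappa$ by \eqref{ab}. Lemma \ref{mass} and \eqref{loss0} then show that
$$
I:=\sum_\kappa\int_{Y\cap S_\kappa}\eta^d\geq0 .
$$
We have $H^d=I+J$, where $J$ is the integral of $\omega^d$ on $Y\setminus\bigcup S_\kappa$. Since $\rho_0$ can be taken arbitrarily small, we get $H^d\geq\int_{Y\setminus\Delta}\omega^d$. This applies to all curves not contained in $\Delta$, so $H$ is nef.

Now take $s=\frac1{10}$, and write $R_\kappa=R_\kappa(s,\epsilon)$. This set contains $S_\kappa$, because $a\leq\rho/\pi<s$ on $S_\kappa$. On $R_\kappa$ we have $\rho<\sqrt{12}$, by \eqref{ab} and \eqref{bounds}. Hence, by \eqref{sep}, every other cusp vector has $\rho'>1/\sqrt{12}>\rho_0$ there. This has two consequences. First, $\eta_\kappa$ agrees with the pull-back of $\eta$ on $R_\kappa$. Second, a point of $\bigcup S_\kappa$ has exactly one preimage under the map $\bigsqcup_\kappa R_\kappa\to\Ph$.

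For a point outside $\Delta$, the number of preimages is the number of cusp vectors satisfying $a+\epsilon b\leq s+\epsilon$ at a lift of this point to $P(T_{\B^n})$. If $\epsilon=0$, this number is at most $M_0=1$, because $a\leq\frac1{10}$ implies $\rho<1$. If $\epsilon=1$, it is at most $M_1=M$ by Proposition \ref{packing}. The divisors $\Delta_\kappa$ are disjoint, so Lemma \ref{mass} gives
$$
H^d-(H-s\Delta-\epsilon E)^d\leq\sum_\kappa\int_{Y_\kappa\cap R_\kappa}\eta_\kappa^d\leq I+M_\epsilon J\leq M_\epsilon H^d .
$$
With \eqref{loss0} and \eqref{loss1}, this proves \eqref{two}.
\end{proof}

\subsection{Symmetric differentials. Proof of Theorem \ref{volume}}

The volume is a birational invariant. We can therefore replace the given subvariety of $Q$ by its strict transform $Y\subset\Ph$, and $\cO_Q(1)$ by $B$. We will prove that
\begin{equation}\label{goal}
\vol(B|_Y)\geq H^d-e_0\qquad\text{and}\qquad e_0\leq\lambda_d\,H^d .
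\end{equation}

Let $E_Y$ be the Cartier divisor cut out by $E$ on $Y$. Since $H|_E$ is trivial, $mH-jE$ restricts to $jB$ on $E_Y$. Filtering by the order of vanishing along $E_Y$, we get
$$
h^0(Y,mB)\geq h^0(Y,mH)-\sum_{j=0}^{m-1}h^0(E_Y,jB).
$$
The bundles $H|_Y$ and $B|_{E_Y}$ are nef. By the asymptotic Riemann--Roch theorem \cite[Corollary 1.4.41]{Laz04}, the right hand side equals $(H^d-e_0)\frac{m^d}{d!}+O(m^{d-1})$. This proves the first inequality.

For the second one, let $k_0$ be the largest index such that $c_{k_0}\geq c_1=\frac d{10}$. The sequence $(c_k)$ is log-concave, so $c_k\geq\frac d{10}$ for $1\leq k\leq k_0$. By Lemma \ref{numbers} and the first inequality in \eqref{two},
$$
e_k\ \geq\ e_0-\sum_{j=1}^{k_0}m_j\ \geq\ e_0-\frac{10}{d}H^d\qquad(0\leq k\leq k_0).
$$
The sum of all the $c_k$ is $1.1^d$, and those with $k>k_0$ are smaller than $\frac d{10}$. Thus $\sum_{k\leq k_0}c_k\geq1.1^d-\frac{d^2}{10}$, and the second inequality in \eqref{two} yields
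$$
e_0-\frac{10}{d}H^d\ \leq\ \frac{M\,H^d}{1.1^d-d^2/10}.
$$
This proves \eqref{goal}. The sequence $\lambda_d$ decreases for $d\geq125$, and $1.1^{125}>149\,000$ gives $\lambda_{125}<0.93$. The theorem now follows from the lower bound on $H^d$ in Proposition \ref{sum}.\qed

\begin{rem}\label{limit}
On the region $\{a+b\leq\tau\}$, we have $\rho(1-\theta)\leq\pi\tau^2/2$. The proof of Proposition \ref{packing} gives a bound independent of $n$ whenever this quantity is smaller than the constant $2$ of Lemma \ref{shimizu}, that is, when $\tau<2/\sqrt\pi$. The proof above needs $\tau>1$. A finer packing estimate would lower the threshold $125$. However, the gain $\tau^d$ is less than $2.1$ when $d=6$, so we do not expect such a refinement to give Conjecture \ref{cad} with its original constant.
\end{rem}

\subsection{Hyperbolicity. Proof of Theorem \ref{main}}

The deduction follows a standard pattern, which goes back to Bogomolov \cite{Bog77}. Fix an ample line bundle $\mathcal A$ on $Q$, with a metric of positive Chern form $\omega_{\mathcal A}$.

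We construct a finite family of subvarieties of $Q$, starting with $Q$ itself. If a member $Y$ has dimension at least $125$, Theorem \ref{volume} provides a non-zero section
$$
\sigma_Y\in H^0\big(Y,\cO_Q(m_Y)\otimes\mathcal A^{-1}\big),\qquad m_Y>0,
$$
and we add to the family the components of its zero locus which do not lie over $D$. The dimension drops at each step, so the process stops. Let $\Sigma$ be the image in $\Xb$ of the union of the members of dimension at most $124$. By construction:
\begin{center}
$(*)$\quad if a subvariety $W\subset Q$ does not lie over $D\cup\Sigma$, then $W\subset Y$ and $\sigma_Y|_W\neq0$ for some member $Y$.
\end{center}

Let $f:\C\to\Xb$ be an entire curve not contained in $D\cup\Sigma$, and let $f_1=[f']:\C\to Q$ be its lift. Apply $(*)$ to the Zariski closure of $f_1(\C)$. Then $\sigma_Y(f')$ is a non-zero holomorphic section of $f_1^*\mathcal A^{-1}$. The function $h=|\sigma_Y(f')|^{2/m_Y}$ is bounded by a constant times $|f'|^2$, for any smooth metric on $\Xb$. Hence, for some $c>0$,
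$$
dd^c\log h\ \geq\ \frac1{m_Y}f_1^*\omega_{\mathcal A}\ \geq\ c\,h\;i\,dt\wedge d\overline t
$$
in the sense of currents. The Ahlfors--Schwarz lemma \cite[\S3]{Dem97} implies that $h=0$, a contradiction. This proves the first point.

Let $V\not\subset D\cup\Sigma$ be a positive dimensional subvariety, and let $\widetilde V\to V$ be a desingularization. The differential induces a map $P(T_{\widetilde V})\dashrightarrow Q$, birational onto a subvariety $W$. By $(*)$, the bundle $\cO_Q(1)|_W$ is big. On a resolution of this map, the differential gives a non-zero morphism from the pull-back of $\cO_Q(1)$ to that of $\cO_{P(T_{\widetilde V})}(1)$. The latter is therefore big, which means that $\Omega_{\widetilde V}$ is big. Some symmetric power of $\Omega_{\widetilde V}$ then contains an ample line bundle, and a theorem of Campana and P\u{a}un \cite{CP19} shows that $K_{\widetilde V}$ is big. This proves the second point.

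When $V=C$ is a curve, the same argument gives
$$
2g(C)-2\ \geq\ \cO_Q(1)\cdot W\ \geq\ \frac{\mathcal A\cdot W}{m_Y}.
$$
There are finitely many integers $m_Y$, and $\deg C$ is at most a fixed multiple of $\mathcal A\cdot W$. This proves the third point.\qed

\section{Picard modular varieties of large discriminant}\label{arith}

In this section, $\ip{\cdot}{\cdot}$ is defined on $K^{n+1}$, and $\Gamma$ is commensurable with the image of the unitary group of $\cO_K^{n+1}$. When the discriminant is large, ordinary horoballs already have bounded overlaps.

\begin{lem}\label{collinear}
Let $R\geq1$, and assume that $|\disc K|>64R^6$. Then a point of $\B^n$ lies in at most $\pi R$ of the horoballs $\{\rho_v\leq R\}$.
\end{lem}
\begin{proof}
Up to a scalar, a power of $T_v$ has entries in $\cO_K$. Taking the trace shows that this scalar lies in $K$. As $T_v^k=1+k(T_v-1)$, the matrix $T_v$ has entries in $K$. A product of such matrices has determinant $1$, and one of its powers is integral up to a root of unity. Its trace therefore lies in $\cO_K$.

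Let $v_1,v_2,v_3$ be cusp vectors with $\rho_{v_j}\leq R$ at the point $[x]$. A direct computation gives
$$
\big|\im\operatorname{tr}(T_{v_1}T_{v_2}T_{v_3})\big|
=\big|\operatorname{Re}\big(\ip{v_1}{v_2}\ip{v_2}{v_3}\ip{v_3}{v_1}\big)\big|
=\tfrac12\big|\det\big(\ip{v_j}{v_l}\big)\big| .
$$
Changing the sign of $\ip{\cdot}{\cdot}$ on $x^\perp$ gives a positive definite form, for which $v_j$ has squared norm $2\rho_{v_j}$. By Hadamard's inequality, the quantity above is at most $4R^3$. A non-real element of $\cO_K$ has imaginary part of modulus at least $\frac12\sqrt{|\disc K|}>4R^3$, so the determinant vanishes. A subspace containing two distinct null lines is non-degenerate. Hence $v_1,v_2,v_3$ are linearly dependent.

We may assume that there are at least two cusp vectors with $\rho_v\leq R$. By the above, all of them lie in one plane of signature $(1,1)$. Replacing $x$ by its normalized orthogonal projection to this plane does not increase their $\rho_v$. We can then take $e$ in the plane, so that $p=0$ and $|\zeta|=1$ in \eqref{decomp}. By \eqref{sep}, the points $\zeta$ are at mutual distance at least $2/R$ on the unit circle. There are at most $\pi R$ of them.
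\end{proof}

Let $L=\frac1{n+1}(K_{\Xb}+D)$. This $\mathbb Q$-line bundle is trivial on $D$. In Siegel coordinates, the Bergman metric endows it with the weight $-\log y$. Let $\omega_X$ be the corresponding Chern form on $X$.

\begin{prop}\label{bigL}
Let $R$ be as in Lemma \ref{collinear}, and let $V\not\subset D$ be a subvariety of dimension $d$, with $(R/\pi)^d>\pi R$. Then $(L-\tau D)|_V$ is big for some rational number $\tau>\frac12$.
\end{prop}
\begin{proof}
We repeat the arguments of Section \ref{global} on $\Xb$, with $L$ in place of $H$ and with $\rho_0<1/R$. On $V$, we have $L^d-(L-tD)^d=t^d\mu$, where $\mu=D\cdot(-D)^{d-1}\geq0$.

Proposition \ref{envelope} is replaced by the following weight, of the type used in \cite{BT18}: take $-\log y$ for $y\leq\frac1{2R}$, and extend it by its tangent line for $y\geq\frac1{2R}$. This is a convex increasing function of the psh function $-y$, so it is psh. It agrees with the Bergman weight where $\rho\geq R$, and equals $\frac R{2\pi}\log|q|^2+O(1)$ near $D_\kappa$. Since $L-tD$ is ample on $D_\kappa$ for $t>0$, the proof of Lemma \ref{mass} applies without change. Summing over the cusps as in Proposition \ref{sum}, with the multiplicity bound of Lemma \ref{collinear}, we obtain
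$$
\Big(\frac R{2\pi}\Big)^d\mu\leq\pi R\,L^d .
$$
The class $L$ is nef, and $L^d>0$. Our hypothesis thus gives $L^d>\tau^d\mu$ for some rational $\tau>\frac12$. Filtering by the order of vanishing along $D$, as in the proof of \eqref{goal}, we find $\vol\big((L-\tau D)|_V\big)\geq L^d-\tau^d\mu>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{picard}]
The inequality $(R/\pi)^d>\pi R$ holds for $R=5$ and $d\geq6$, and for $R=32$ and $d\geq2$. The corresponding values of $64R^6$ are $10^6$ and $2^{36}$. By Noetherian induction, it suffices to find, in each $V$ as in Proposition \ref{bigL}, a proper algebraic subset containing the entire curves and the subvarieties which are not of general type. We use the method of \cite{Nad89,Rou16,Cad18}. Let $\sigma$ be a non-zero section of $m(L-\tau D)$ on $V$, viewed as a section of $mL$. Its norm satisfies $|\sigma|^2\leq C|q|^{2m\tau}y^m$ near $D$, and in particular it is bounded.

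Let $f:\C\to V$ be an entire curve not contained in $D\cup\{\sigma=0\}$. Choose $\beta$ with $\frac1\tau<\beta<2$, and put $h=|\sigma\circ f|^{2\beta/m}\|f'\|^2$. Near a point $t_0\in f^{-1}(D)$, we have $\|f'\|^2\leq C|t-t_0|^{-2}$, so $h$ tends to $0$ at $t_0$. Elsewhere, the curvature of the ball gives $dd^c\log\|f'\|^2\geq2f^*\omega_X$, and so
$$
dd^c\log h\geq(2-\beta)f^*\omega_X\geq c\,h\;i\,dt\wedge d\overline t .
$$
This inequality extends across $f^{-1}(D)$, and contradicts the Ahlfors--Schwarz lemma.

Let $W\subset V$ be a positive dimensional subvariety not contained in $D\cup\{\sigma=0\}$. Let $j:\widetilde W\to W$ be a desingularization such that $F=(j^*D)_{\mathrm{red}}$ has normal crossings. The metric induced by the Bergman metric on $K_{\widetilde W}$ has Chern form at least $(\dim W+1)\,j^*\omega_X$, and has Poincar\'e growth along $F$ (see \cite[Propositions 2.4 and 3.1, and the proof of Theorem 2]{Cad18}). Hence $K_{\widetilde W}+F-2j^*L$ is pseudo-effective. In the decomposition
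$$
K_{\widetilde W}=\big(K_{\widetilde W}+F-2j^*L\big)+\big(j^*D-F\big)+\frac1\tau\,j^*(L-\tau D)+\Big(2-\frac1\tau\Big)j^*L,
$$
the first three terms are pseudo-effective and the last one is big. So $W$ is of general type.
\end{proof}

\end{document}
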